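# Positivity of ıcanonical bases, and categorification of the canonical basis, in all symmetric types

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the ıcanonical basis of a quasi-split ıquantum group of any symmetric Kac–Moody type is positive for multiplication, comultiplication, the bilinear form and the transition to Lusztig's basis. The proof realizes this basis by exponentially twisted perverse sheaves. We also prove Webster's conjecture that, in every symmetric type, the indecomposable 1-morphisms of the categorified quantum group give Lusztig's canonical basis.

## 1. Introduction

Let $(a_{ij})_{i,j\in I}$ be a symmetric generalized Cartan matrix, $\mathbf U$ its quantum group, and $\dot{\mathbf B}$ the canonical basis of the modified form $\dot{\mathbf U}$. Put $\mathcal A=\mathbb Z[v^{\pm1}]$ and $\mathcal A^+=\mathbb N[v^{\pm1}]$.

**Previous results.** In type ADE, Webster [We1] proved that $\dot{\mathbf B}$ consists of the classes of the self-dual indecomposable 1-morphisms of the Khovanov–Lauda–Rouquier 2-category $\dot{\mathcal U}$. He deduced positivity of multiplication, and predicted the same categorification in all symmetric types. Fang and He [FH2, FH3] recently proved Lusztig's positivity conjecture [Lu1, 25.4.2] in all symmetric types, without categorification. Lee [Lee] identified the crystal of the indecomposable 1-morphisms, which does not determine their classes.

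The quantum group is the diagonal member of the larger family of ıquantum groups, whose canonical bases were constructed by Bao and Wang [BW1, BW2]. Outside the diagonal case, positivity was known in finite and affine type AIII [LW, FL, Ba, F+] and in split rank one [BWW1]. Brundan, Wang and Webster [BWW2] categorified all quasi-split ıquantum groups of symmetric type, but the resulting basis is not known to be the ıcanonical basis.

**New results.** Fix a diagram involution $\tau$ of $I$, possibly trivial. As in [BWW2], fix integers $s_i$ with
$$s_i=-1\ \text{ if }\tau i=i,\qquad s_i\ge0,\quad s_i+s_{\tau i}=-a_{i,\tau i}\ \text{ if }\tau i\ne i .$$
The ıquantum group $\mathbf U^\imath\subset\mathbf U$ is generated by its Cartan part and the elements
$$B_i=F_i+v^{s_i}E_{\tau i}K_i^{-1}.$$
Write $\mathbf B(\lambda)$ and $\mathbf B^\imath(\lambda)=\{b^\imath\}$ for the canonical and ıcanonical bases of the integrable highest weight module $V(\lambda)$. Write $\dot{\mathbf B}^\imath$ for the ıcanonical basis of $\dot{\mathbf U}^\imath$.

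**Theorem A.**

- (a) For $b\in\mathbf B(\lambda)$, we have $b^\imath\in b+v^{-1}\mathbb N[v^{-1}]\,\mathbf B(\lambda)$.
- (b) For $u\in\dot{\mathbf B}^\imath$, each component $\Delta(u)(1_\zeta\otimes1_\mu)$ lies in $\mathcal A^+(\dot{\mathbf B}^\imath\otimes\dot{\mathbf B})$, and each $u1_\mu$ lies in $\mathcal A^+\dot{\mathbf B}$.
- (c) We have $\dot{\mathbf B}^\imath\cdot\dot{\mathbf B}^\imath\subset\mathcal A^+\dot{\mathbf B}^\imath$ and $\dot{\mathbf B}^\imath\cdot\mathbf B^\imath(\lambda)\subset\mathcal A^+\mathbf B^\imath(\lambda)$.
- (d) For $u,u'\in\dot{\mathbf B}^\imath$, we have $(u,u')\in\delta_{u,u'}+v^{-1}\mathbb N[[v^{-1}]]$.

The diagonal case of (b) and (c) is Lusztig's conjecture. To my knowledge, Theorem A is new already for the finite types AI and DI in general rank, and for EI, EII, EV and EVIII.

**Theorem B.** Work over a field of characteristic zero, with $Q_{ij}(y,z)=(-1)^{\#(i\to j)}(y-z)^{-a_{ij}}$ for some orientation. In every symmetric type, the classes of the self-dual indecomposable 1-morphisms of $\dot{\mathcal U}$ form $\dot{\mathbf B}$. The same holds for Webster's categorification $\mathcal X^{(-\lambda,\mu)}$ of ${}^\omega V(\lambda)\otimes V(\mu)$ and its canonical basis.

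We do not treat pairs that are not quasi-split, and we do not identify $\dot{\mathbf B}^\imath$ with the basis of [BWW2].

**Method.** We use sheaves on the space of pairs consisting of a quiver representation and an alternating form. In split type with a single edge, no orientation is compatible with the required duality. We therefore impose invariance of the form through a Heisenberg action, using Gaussian sheaves as in the geometric Weil representation [LL]. The quasi K-matrix then becomes a sum of Gaussians, and the ıbar involution becomes Verdier duality.

Two ideas come from Fang and He: approximation by Demazure modules [FH1], and deducing multiplication from comultiplication by adding vertices [FH3]. In the diagonal case our construction is related to Lusztig's topological basis [Lu3]. The proof of Theorem B, in §9, uses only §2.1.

## 2. Algebraic preliminaries

### 2.1. Quantum groups

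We follow [Lu1]. Thus $\mathbf f$ has generators $\theta_i$, canonical basis $\mathbf B$, a bilinear form, and coproduct $r(x)=r_i(x)\otimes\theta_i+\cdots$. These structures are positive on $\mathbf B$ [Lu1, 14.4.13]. Also
$$\Delta E_i=E_i\otimes1+K_i\otimes E_i,\qquad \Delta F_i=F_i\otimes K_i^{-1}+1\otimes F_i .$$

The choice of weight lattice is immaterial. We take $\mathbb ZI\oplus\bigoplus\mathbb Z\omega_i$, with $i\cdot j=a_{ij}$, $\omega_i\cdot j=\delta_{ij}$ and $\omega_i\cdot\omega_j=0$. For $\nu\in\mathbb ZI$, we write $\nu_i$ for the coefficient of $i$. Extremal vectors are denoted $\eta_{w\lambda}$. The symbol $\mathcal L$ denotes the $\mathbb Z[v^{-1}]$-span of the relevant canonical basis.

We use three facts.

**(F1)** An integral vector $x$ with $(x,x)\in1+v^{-1}\mathbb Q[[v^{-1}]]$ is congruent modulo $v^{-1}\mathcal L$ to plus or minus a canonical basis vector [Lu1, 14.2.2].

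**(F2)** For $b\in\mathbf B$, we have $b^+\eta_{w\lambda}\in\mathbf B(\lambda)\cup\{0\}$. The spaces $\mathbf U^+\eta_{w\lambda}$ increase along the Bruhat order and exhaust $V(\lambda)$ [Ka1], [Ka2, §8.2].

**(F3)** Enlarge $I$ by a vertex $j$ with $a_{ij}=-i\cdot\mu$, and let $M\ge1$. Then the isomorphism $\mathbf UF_j\eta_{M\omega_j}\cong V(\mu)$ identifies canonical bases.

For (F3), note that the form is rescaled by an element of $1+v^{-1}\mathbb Z[v^{-1}]$. A nonzero $b^-F_j\eta_{M\omega_j}$ is bar-invariant, so it is canonical up to sign by (F1). Positivity of $b\theta_j$ fixes the sign.

### 2.2. ıCanonical bases

Put $\Sigma=\sum_i\mathbb N(i+\tau i)$ and $k_i=K_{\tau i}K_i^{-1}$. An ıweight is a weight modulo all $\mu+\tau\mu$. We have
$$\Delta B_i=B_i\otimes K_i^{-1}+1\otimes F_i+v^{s_i}k_i\otimes E_{\tau i}K_i^{-1}.\tag{1}$$

We recall the following from [BW1, BW2].

- There is a unique series $\Upsilon=\sum_{\xi\in\Sigma}\Upsilon_\xi$, with $\Upsilon_\xi\in\mathbf f_\xi\cong\mathbf U^+_\xi$ and $\Upsilon_0=1$, such that $B_i\Upsilon=\Upsilon\overline{B_i}$.
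- The map $\Psi(m)=\Upsilon\bar m$ is an involution of $V(\lambda)$ commuting with the $B_i$. The vector $b^\imath$ is its unique fixed vector in $b+v^{-1}\mathcal L$. The weights of $b^\imath-b$ lie in $\operatorname{wt}b+(\Sigma\setminus0)$.
- The elements $b^\imath_\zeta\in\dot{\mathbf B}^\imath$, for $b\in\mathbf B$ and an ıweight $\zeta$, are integral and bar-invariant. They satisfy $b_\zeta^\imath\eta_\lambda=(b^-\eta_\lambda)^\imath$ for $\lambda\gg0$ in the class $\zeta$.
- The form on $\dot{\mathbf U}^\imath1_\zeta$ is the $v^{-1}$-adic limit $(u,u')=\lim_\lambda(u\eta_\lambda,u'\eta_\lambda)$.

The series $\Xi=\overline\Upsilon$ satisfies $\overline{B_i}\,\Xi=\Xi B_i$. Comparing coefficients of $K_i$ by [Lu1, 3.1.6] gives
$$r_i(\Xi_\xi)=(v-v^{-1})\,v^{\,i\cdot\xi'-s_i}\,\theta_{\tau i}\,\Xi_{\xi'},\qquad \xi'=\xi-i-\tau i.\tag{2}$$

### 2.3. The coproduct on modules

Let $I^\bullet=I\times\{0,-,+\}$ be three disjoint copies of the diagram, with $\tau(i,\epsilon)=(\tau i,-\epsilon)$. Its parameters are $s_i$ on the copy $0$ and zero elsewhere. Its simple modules are $V_0\otimes V_-\otimes V_+$, where $V_\epsilon=V(\lambda_\epsilon)$.

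Twist $V_-$ by the automorphism $\omega\tau$, which exchanges $E_i$ and $F_{\tau i}$. On ${}^{\omega\tau}V_-\otimes V_+$, the generators $B_{(i,+)}$ and $B_{(\tau i,-)}$ then act as $\Delta F_i$ and $\Delta E_i$. Hence the ıcanonical basis for $I^\bullet$ is the tensor product of $\mathbf B^\imath(\lambda_0)$ with Lusztig's canonical basis of ${}^{\omega\tau}V_-\otimes V_+$ [Lu1, 24.3].

Let $h$ be the linear function with $h(i)=(s_{\tau i}-s_i)/2$ and $h(\omega_i)=0$. Define the integer
$$g(\mu,\mu')=(\mu-\tau\mu)\cdot\mu'-\tfrac12\,\mu'\cdot\tau\mu'+h(\mu').$$
Let $v^g$ act on a tensor of weights $(\mu,\mu')$ by $v^{g(\mu,\mu')}$. Write $\jmath$ for the standard embeddings $V(\lambda+\lambda')\to V(\lambda)\otimes V(\lambda')$. Define
$$\tilde\jmath=(\Psi\otimes\bar{\ })\,\jmath\,\Psi,\qquad \Phi=(v^g\tilde\jmath\otimes1)\,\jmath:\ V(\lambda_0+\lambda_-+\lambda_+)\to V_0\otimes{}^{\omega\tau}V_-\otimes V_+ .$$

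**Lemma 1.** The map $\Phi$ is $\mathbf U^\imath$-linear. It sends the highest weight vector to a power of $v$ times $\eta_{\lambda_0}\otimes\eta_{\lambda_-}\otimes\eta_{\lambda_+}$.

*Proof.* By (1), $\tilde\jmath$ intertwines $B_i$ with
$$B_i\otimes K_i+1\otimes F_i+v^{-s_i}k_i^{-1}\otimes E_{\tau i}K_i .$$
Conjugation by $v^g$ turns these three terms into $B_i\otimes K_{\tau i}$, $\ v^{s_i}k_i\otimes F_iK_{\tau i}$ and $1\otimes E_{\tau i}$. Their sum is $(1\otimes\omega\tau)\Delta B_i$. All the maps preserve ıweights, so linearity follows from coassociativity. The last assertion is immediate. ∎

## 3. The preprojective quotient of $\mathbf f$

### 3.1. Hall algebras

Fix an odd prime power $q$. Each argument involves finitely many degrees, and we enlarge $\mathbb F_q$ freely. In formulas for functions over $\mathbb F_{q^n}$, the letter $v$ means $-q^{n/2}$.

Choose spaces $A_{ij}$ of dimension $-a_{ij}$ for $i\neq j$, and a total order on $I$. For $I$-graded spaces put
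$$\mathbb E_{P\to P'}=\bigoplus_{i\ne j}A_{ij}\otimes\operatorname{Hom}(P_i,P'_j),$$
and let $\mathsf E_{P\to P'}$ be the part with $i<j$. Thus $\mathsf E_P=\mathsf E_{P\to P}$ is a representation space of an acyclic quiver, with group $G_P=\prod GL(P_i)$. Linear maps between $I$-graded spaces are taken to be graded. The Euler form is
$$\langle\dim P,\dim P'\rangle=\dim\operatorname{Hom}(P,P')-\dim\mathsf E_{P\to P'},$$
and its symmetrization is the form $\cdot$.

The Hall algebra of $G_P$-invariant functions has the operations
$$(\phi_1\phi_2)(x)=\sum_{K\ x\text{-stable}}v^{-\dim\operatorname{Hom}(P/K,K)-\dim\mathsf E_{P/K\to K}}\,\phi_1(x_{P/K})\,\phi_2(x_K),$$
$$(r\phi)(x_1,x_2)=v^{\langle\dim P^1,\dim P^2\rangle}\sum_{y\in\mathsf E_{P^1\to P^2}}\phi(x_1+x_2+y).$$
They are adjoint for the form $(\phi,\phi')=v^{2\dim G_P}|G_P|^{-1}\sum_x\phi(x)\phi'(x)$.

By Ringel and Green [Gr], there is a homomorphism $\chi$ from ${}_{\mathcal A}\mathbf f$ to the Hall algebra that preserves $r$ and the form. By Lusztig [Lu2] (see also [Sch]), $\chi(b)$ is the trace function of an equivariant perverse sheaf $L_b$, pure of weight zero. The $L_b$ are geometrically simple, self-dual and distinct.

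### 3.2. Preprojective modules

We recall some standard facts about acyclic quivers. Preprojective modules are closed under submodules and extensions. They form an open subset $\mathsf E_P^{pp}$ with finitely many orbits. Every module is $M\oplus M'$, where $M$ is preprojective and $M'$ has no preprojective summand, and then $\operatorname{Hom}(M',M)=\operatorname{Ext}^1(M,M')=0$. Having no preprojective summand is also an open condition. For the Coxeter transformation $c$, we have $c^n\dim M'>0$ for all $n\ge0$ whenever $M'\ne0$.

**Lemma 2.** The characteristic function of each preprojective orbit lies in the span of $\chi({}_{\mathcal A}\mathbf f)$.

*Proof.* Constant functions lie in this span, by acyclicity. Up to powers of $v$, the constant function is $\sum1^{pp}_{\nu'}1'_{\nu''}$, where $1'$ is the indicator of having no preprojective summand. For $\nu\ne0$, one of $1_\nu^{pp}$ and $1'_\nu$ vanishes, since their supports are disjoint open sets. By induction both lie in the span.

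The indicator of a decomposable preprojective module is a multiple of a suitably ordered product of the indicators of its summands. There is at most one indecomposable preprojective module of each dimension, so a second induction finishes the proof. ∎

Let $J\subset\mathbf f$ be spanned by those $b$ for which $L_b$ vanishes on $\mathsf E^{pp}$. The remaining $L_b$ restrict to distinct intersection complexes of orbits. By Lemma 2, their trace functions form a basis of the invariant functions on $\mathsf E^{pp}$. The closure properties above show that $J$ is a left ideal and a coideal. Put $\mathcal P=\mathbf f/J$.

From now until §9, $w$ denotes an element equal to the longest element on each finite component of $I$, and to $c^{-n}$ on the other components. The words $c^{-n}$ are reduced [Sp], so these elements are cofinal in the Bruhat order.

**Lemma 3.** The map $x\mapsto x^+\eta_{w\lambda}$ factors through a map $\pi:\mathcal P\to V(\lambda)$.

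*Proof.* For weight reasons, the map kills $J_w=\sum_{w^{-1}\nu>0}\mathbf f\,\mathbf f_\nu$. Let $x\in{}_{\mathcal A}\mathbf f$ be orthogonal to $J_w$. Then $r(x)$ has no component whose second degree $\nu$ satisfies $w^{-1}\nu>0$.

For $M\oplus M'$ as above with $M'\ne0$, this gives $(r\chi x)(M,M')=0$. Since $\operatorname{Ext}^1(M,M')=0$, we get $(\chi x)(M\oplus M')=0$. So $\chi x$ is supported on $\mathsf E^{pp}$ over every $\mathbb F_{q^n}$, and therefore $x\perp J$. Nondegeneracy of the form gives $J\subset J_w$. ∎

On the degree completion of $\mathcal P$, define $\Psi(x)=\Upsilon\bar x$ and $\tilde r=(\Psi\otimes\bar{\ })\,r\,\Psi$. The map $\pi$ commutes with $\Psi$, and it kills all degrees $\kappa\not\le\lambda-w\lambda$.

### 3.3. Classes of mixed complexes

We use the weight formalism of [BBD] and write $\langle1\rangle=[1](\frac12)$. On $\mathsf E^{pp}(\mathbb F_{q^n})$, the trace function of an equivariant mixed complex $L$ has the form $\sum_ba_b(n)\chi(b)$, with $a_b(n)=\sum\pm\alpha^n$. Replace each sequence $\alpha^n$ by $(-v)^{\text{weight of }\alpha}$. This defines a class $[L]\in\mathcal P$.

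Distinct sequences $\alpha^n$ are linearly independent. The replacement is therefore a well-defined ring homomorphism, and it sends $-q^{n/2}$ to $v$. Consequently, identities of trace functions on $\mathsf E^{pp}$ that hold for all $n$, and involve only $r$ and left multiplication by ${}_{\mathcal A}\mathbf f$, give the same identities of classes.

We have $[\mathbb DL]=\overline{[L]}$. If $L$ is pure of weight zero, then $[L]$ has coefficients in $\mathcal A^+$. If $L$ has weights $\le0$ and perverse degrees $\le k$, then only powers $v^j$ with $j\le k$ occur in $[L]$ [BBD, §5.4].

## 4. The quasi K-matrix as a sum of Gaussians

### 4.1. Gaussians

Fix a nontrivial additive character $\psi$ of $\mathbb F_q$, extended to $\mathbb F_{q^n}$ by the trace. Let $\Omega$ be the symplectic form on a space $\mathsf E\oplus\mathsf E^*$. A vector $(a,b)$ acts on functions on $\mathsf E$ by
$$((a,b)\phi)(x)=\psi\big(\Omega(b,x+a/2)\big)\,\phi(x+a).\tag{3}$$
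Isotropic subspaces act as groups.

Let $N$ be Lagrangian, with projection $\bar N\subset\mathsf E$. The $N$-invariant functions are the multiples of the unit vector $\gamma_N$, which vanishes off $\bar N$ and satisfies
$$\gamma_N(a)=v^{-\dim\bar N}\,\psi\big(-\Omega(b,a)/2\big)\qquad\text{for }(a,b)\in N.\tag{4}$$
These Gaussians are multiplicative under direct sums.

**Lemma 4.** Suppose that $\mathbb G_m$ acts on $\mathsf E$ without zero weight, preserving $N$ and a subspace $S$. Put $M=S\oplus S^\perp$. Then
$$\sum_{x\in S}\gamma_N(x)=v^{\dim S-\dim N/(N\cap M)}.$$

*Proof.* The quadratic form in (4) is invariant, so it is a bilinear pairing between the positive and negative weight spaces. Its Gauss sum over $S\cap\bar N$ is thus a power of $v^2$. Hence the left side is a power of $v$, and it suffices to compute its absolute value.

Let $p_N$ and $p_M$ be the averaging projectors. Nonzero vectors act in (3) with trace zero, so
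$$|\langle\gamma_N,\gamma_M\rangle|^2=\operatorname{tr}(p_Np_M)=|N\cap M|/|N|.$$
Finally, $\gamma_M=v^{-\dim S}1_S$. ∎

### 4.2. Alternating forms

Give $A=\bigoplus A_{ij}$ a symplectic form pairing $A_{ij}$ with $A_{ji}$. Together with the trace, it identifies $\mathbb E_P$ with $\mathsf E_P\oplus\mathsf E_P^*$.

Choose an involution $\sigma$ of $A$ that negates the form, sends $A_{ij}$ to $A_{\tau j,\tau i}$, and has $(-1)$-eigenspace of dimension $s_i$ on $A_{i,\tau i}$. Such an involution exists:

- If $\tau$ moves $\{i,j\}$, choose $\sigma$ on $A_{ij}\oplus A_{ji}$ and use its inverse on the image.
- If $\tau$ fixes $i$ and $j$, exchange dual bases of $A_{ij}$ and $A_{ji}$.
- If $j=\tau i$, choose $\sigma$ on $A_{ij}$ and use minus its transpose on $A_{ji}$.

For an $A$-valued linear map $x$, let $x^\sigma$ be its transpose with $\sigma$ applied to the coefficients.

Let $\mathrm{Alt}_P$ be the space of alternating forms $f:P\to P^*$ that pair $P_i$ only with $P_{\tau i}$. If $\dim P=\nu$, its $G_P$-orbits are indexed by the dimension $\kappa\in\nu-\Sigma$ of the radical. Define
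$$\Gamma_P=\Big\{e\in\bigoplus A_{ij}\otimes\operatorname{Hom}(P_{\tau i}^*,P_j): e^\sigma=-e\Big\},\qquad N_f=\Gamma_P\,f\subset\mathbb E_P .$$
Since $(ef)^\sigma=fe$, we have $\Omega(ef,e'f)=-\Omega(ef,e'f)$. So $N_f$ is isotropic.

Suppose that $P=X\oplus K$ and $f=f_X\oplus f_K$, with $f_X$ nondegenerate. Writing $e$ in blocks gives
$$N_f=N_{f_X}\oplus N_f^\times\oplus N_{f_K}.\tag{5}$$
Here $N_{f_X}$ is the fixed space of $x\mapsto f_X^{-1}x^\sigma f_X$, and it is Lagrangian in $\mathbb E_X$. The space $N_f^\times$ is the graph of
$$\mathbb E_{X\to K}\to\mathbb E_{K\to X},\qquad z\mapsto f_X^{-1}z^\sigma f_K,\tag{6}$$
and it is Lagrangian in $\mathbb E^\times=\mathbb E_{X\to K}\oplus\mathbb E_{K\to X}$.

In particular, suppose that $K$ is the radical of $f$, and write $\mathsf E_P=\mathsf E_K\oplus\mathsf E'$. Then $N_f=N_{f_X}\oplus\mathbb E_{X\to K}$ is Lagrangian in $\mathsf E'\oplus\mathsf E'^*$.

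Put $Z_P=\mathrm{Alt}_P\times\mathsf E_P$. Consider the $G_P$-invariant functions on $Z_P$ that are $N_f$-invariant over each $f$. They are exactly the functions
$$\phi^P(f,x_K+x')=v^{-\dim G_Pf}\,\gamma_{N_f}(x')\,\phi_\kappa(x_K),\qquad K=\operatorname{rad}f,\quad\kappa=\dim K,\tag{7}$$
where $\phi=(\phi_\kappa)$ is a family of Hall algebra elements. Formula (7) does not depend on the complement $X$: it vanishes unless $x$ preserves $K$, and then it depends only on $x_K$ and $x_{P/K}$.

Since $\dim G_Pf=\dim\mathrm{Alt}_X+\dim\operatorname{Hom}(K,X)$, summing (7) gives
$$\sum_f\phi^P(f,\cdot)=\sum_{\xi\in\Sigma}H_\xi\,\phi_{\nu-\xi},\qquad H_\xi=v^{-\dim\mathrm{Alt}_X}\sum_{f\in\mathrm{Alt}_X\text{ nondegenerate}}\gamma_{N_f},\tag{8}$$
where $\dim X=\xi$.

**Proposition 5.** For every Hall algebra element $\phi$, we have $H_\xi\phi=\chi(\Xi_\xi)\phi$ on $\mathsf E^{pp}$, after clearing the denominators of $\Xi_\xi$.

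*Proof.* We first show that $H$ satisfies (2). Fix a line $D\subset X_i$. For nondegenerate $f$, the space $W=D^\perp/D$ is a hyperplane in $X/D$, of dimension $\xi'$. It carries a nondegenerate form $f_W$. Each pair $(W,f_W)$ arises from $(v^2-1)v^{2\xi'_i}$ forms $f$, and
$$\dim\mathrm{Alt}_X=\dim\mathrm{Alt}_W+1+2\xi_i'.$$

For a given $f$, split $X=D'\oplus W\oplus D$ with $W$ orthogonal to $D'\oplus D$. Give the summands weights $-1,0,1$. Then $N_f=N_{f_W}\oplus N$, where $N$ is Lagrangian in the sum of the nonzero weight spaces of $\mathbb E_X$.

The weight $-1$ part of $N$ is a graph over $\mathbb E_{D\to W}$. The weight $-2$ part is $A_{i,\tau i}^{\sigma=-1}$, which is zero if $\tau i=i$. Hence
$$d:=\dim N_{<0}=2\xi_i'-i\cdot\xi'+s_i+\delta_{i,\tau i}.$$

To compute $r_i$, we restrict $\gamma_N$ to the representations that kill $D$ and sum over $\mathsf E_{X/D\to D}$. Each $z\in\mathbb E_{D'\to W}$ lifts to an element $z+z'\in N$ with $z'\in\mathbb E_{W\to D}$. The resulting function is therefore $\mathbb E_{D'\to W}$-invariant, so it equals $C\gamma_{\mathbb E_{D'\to W}}$ for a constant $C$. Lemma 4, with $S$ the positive weight space, gives
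$$C=v^{\dim\mathsf E_{X/D\to D}-d},\qquad\text{so}\qquad v^{\langle\xi-i,i\rangle}C=v^{\xi_i-1-d}.$$
Summing over $f$ and comparing with the Hall product, we obtain
$$r_i(H_\xi)=(v-v^{-1})\,v^{\xi_i-1-d+\xi_i'}\,\theta_{\tau i}H_{\xi'}.$$
Since $\xi_i-1=\xi'_i+\delta_{i,\tau i}$, this is (2).

By adjunction, (2) recursively determines the pairing with every monomial in the $\theta_i$. Thus $H_\xi-\chi(\Xi_\xi)$ is orthogonal to the image of $\chi$. That image is a subcoalgebra, so $(H_\xi-\chi(\Xi_\xi))\phi$ is orthogonal to it as well. Now apply Lemma 2. ∎

## 5. Twisted sheaves

An element $e\in\Gamma_P$ acts on $Z_P$ by $(f,x)\mapsto(f,x+a)$, where $ef=(a,b)$. Let $\mathscr L_\psi$ be the Artin–Schreier sheaf. Call a bounded mixed complex $\mathcal F$ on $Z_P$ *admissible* if there are isomorphisms
$$\mathrm{act}^*\mathcal F\cong\mathrm{pr}^*\mathcal F\ \text{ on }G_P\times Z_P,$$
$$\mathrm{act}^*\mathcal F\otimes\mathscr L_\psi\big(\Omega(b,x+a/2)\big)\cong\mathrm{pr}^*\mathcal F\ \text{ on }\Gamma_P\times Z_P .$$
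Admissibility is preserved by perverse cohomology, by restriction to the strata $Z^\kappa=\{\dim\operatorname{rad}f=\kappa\}$, and by extension by zero or intermediate extension from them. Verdier duality replaces $\psi$ by $\psi^{-1}$. Everything below holds for both characters.

For $f$ with radical $K$ of dimension $\kappa$, put
$$\mathcal F_\kappa=\mathcal F|_{\{f\}\times\mathsf E_K}\langle-\dim G_Pf-\dim\bar N_f\rangle,\qquad \operatorname{ch}\mathcal F=\sum_{\kappa\in\nu-\Sigma}[\mathcal F_\kappa]\in\mathcal P .$$
If $\phi_\kappa$ is the trace function of $\mathcal F_\kappa$, then the trace function of $\mathcal F$ is $\phi^P$.

**Lemma 6.** The functor $\mathcal F\mapsto\mathcal F_\kappa$ is an equivalence from admissible perverse sheaves on $Z^\kappa$ to mixed equivariant perverse sheaves on $\mathsf E_K$. It preserves weights and commutes with $\mathbb D$.

*Proof.* Since $Z^\kappa=G_P\times^{\operatorname{Stab}f}\mathsf E_P$, we may restrict to the fibre over $f$. The subgroup $N_f\cap\mathsf E'^*=\bar N_f^\perp$ acts by characters. This forces the support into $\mathsf E_K\times\bar N_f$.

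Let $\mathscr G$ be the rank one local system on $\bar N_f$ defined by the quadratic form in (4). After tensoring with $\mathscr G^{-1}$, the remaining condition is invariance under translation by $\bar N_f$. So the restriction to the fibre is $\mathcal F_\kappa\boxtimes\mathscr G$, up to the stated shift.

Conversely, every such product is $N_f$-equivariant. It is $\operatorname{Stab}f$-equivariant by the intrinsic description following (7). The remaining assertions follow from the product formula. ∎

## 6. Hyperbolic localization

Let $\mathbb G_m$ act on $P=P^0\oplus P^-\oplus P^+$ with weights $0,-1,1$. Write $\nu^\bullet=(\nu^0,\nu^-,\nu^+)$ for the dimensions. The fixed space $(Z_P)_0$ is the space $Z$ for the datum $I^\bullet$. Define $T=p_!\iota^*$ using
$$(Z_P)_0\xleftarrow{\ p\ }(Z_P)_{\ge0}\xrightarrow{\ \iota\ }Z_P .$$
The weight zero parts of $G_P$ and $\Gamma_P$ act on this diagram, and the twisting function factors through $p$. So $T$ preserves admissibility.

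By Braden's theorem [Br], $\mathbb DT\mathbb D$ is the corresponding functor for the inverse action, and $T$ preserves purity and weight. Write $T=T_+$ when $P^-=0$, and $T=T_-$ when $P^+=0$. Thus $T_-\cong\mathbb DT_+\mathbb D$.

Set
$$t(\kappa^\bullet)=\langle\kappa^0+\kappa^-,\kappa^+\rangle-\langle\kappa^0,\kappa^-\rangle+g(\kappa^0,\kappa^-).$$

**Lemma 7.** Let $K\subset P$ be the radical of a form of weight zero, with $\dim K=\kappa^\bullet$. Then, as functions on $(\mathsf E_K)_0$,
$$v^{t(\nu^\bullet)}\,(T\phi^P)_{\kappa^\bullet}=v^{t(\kappa^\bullet)}\,(T\phi^K)(0,\cdot).$$

*Proof.* Choose a graded splitting $P=X\oplus K$, and write the form as $f_X\oplus0$. Put
$$\mathsf T=\mathrm{Alt}_X\oplus\operatorname{Hom}(K,X)\oplus\bar N_{f_X}\oplus\mathsf E_{X\to K}.$$
By definition,
$$(T\phi^P)_{\kappa^\bullet}(x)=v^{\dim\mathsf T_0}\sum_{f\in f_X+(\mathrm{Alt}_P)_{>0}}\ \sum_{y\in(\mathsf E_P)_{>0}}\phi^P(f,x+y).$$

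*Step 1: reduction to block diagonal forms.* The positive weight unipotent subgroup of $G_P$ preserves $x+(\mathsf E_P)_{>0}$. It conjugates each $f$ in the sum to $f_X\oplus f_K$, where $f_K\in(\mathrm{Alt}_K)_{>0}$ is the Schur complement. To see this, first move the orthogonal complement of $X$ to $K$, and then use the unipotent square root of $f_X^{-1}f|_X$. The forms with a given $f_K$ are parametrized by $(\mathrm{Alt}_X\oplus\operatorname{Hom}(K,X))_{>0}$.

For $f=f_X\oplus f_K$, formulas (5) and (7) give
$$\phi^P(f,\cdot)=v^{-\dim\mathrm{Alt}_X-\dim\operatorname{Hom}(K,X)}\ \gamma_{N_{f_X}}\otimes\gamma_{N_f^\times}\otimes\phi^K(f_K,\cdot).$$

*Step 2: the two Gaussian sums.* The quadratic form of $\gamma_{N_{f_X}}$ vanishes in positive weights. So the first factor sums to $v^{2\dim(\bar N_{f_X})_{>0}-\dim\bar N_{f_X}}$.

The sum of the second factor over $S=\mathsf E^\times_{>0}$ is independent of $f_K$. Indeed, a homogeneous Lagrangian splitting of $X$ gives a second $\mathbb G_m$, acting with weights $\pm1$ on $X$ and trivially on $K$. Lemma 4 applies to this action. It shows that the sum depends only on $\dim(N_f^\times\cap M)$, where $M=S\oplus S^\perp$.

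The space $M$ is the sum of its intersections with the two blocks of $\mathbb E^\times$, and $\mathbb E^\times_{>0}\subset M\subset\mathbb E^\times_{\ge0}$. Since the map (6) strictly raises weights, we get $N_f^\times\cap M\cong\mathbb E_{X\to K}\cap M$. We may therefore take $f_K=0$, and the sum is $v^{2\dim(\mathsf E_{X\to K})_{>0}-\dim\mathsf E_{X\to K}}$.

Write $\operatorname{sg}Y=\dim Y_{>0}-\dim Y_{<0}$. We have shown that
$$(T\phi^P)_{\kappa^\bullet}=v^{\operatorname{sg}\mathsf T}\,(T\phi^K)(0,\cdot).$$

*Step 3: the exponent.* Write $\dim X=(\xi^0,\alpha,\tau\alpha)$, with $\tau\xi^0=\xi^0$. Symmetry under $\tau$ gives $\operatorname{sg}\mathrm{Alt}_X=0$. Taking the trace of $e\mapsto e^\sigma$ shows that $\dim\Gamma_Y-h(\dim Y)$ is unchanged when $\tau$ is applied to $\dim Y$. Hence $\operatorname{sg}N_{f_X}=\operatorname{sg}\Gamma_X=-2h(\alpha)$. Also,
$$\operatorname{sg}\mathsf E_X=\langle\tau\alpha,\alpha\rangle-\langle\alpha,\tau\alpha\rangle+2\langle\xi^0,\alpha-\tau\alpha\rangle .$$
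For $N=N_{f_X}$, the exact sequence $0\to(\mathsf E_X/\bar N)^*\to N\to\bar N\to0$ gives $2\operatorname{sg}\bar N=\operatorname{sg}N+\operatorname{sg}\mathsf E_X$. Therefore
$$\begin{aligned}\operatorname{sg}\mathsf T={}&-h(\alpha)+\tfrac12\big(\langle\tau\alpha,\alpha\rangle-\langle\alpha,\tau\alpha\rangle\big)+\langle\xi^0,\nu^--\nu^+\rangle\\&-\langle\alpha,\kappa^0+\kappa^+\rangle+\langle\tau\alpha,\kappa^0+\kappa^-\rangle .\end{aligned}$$
Expanding the definition of $t$ shows that this equals $t(\kappa^\bullet)-t(\nu^\bullet)$. ∎

**Proposition 8.** Let $\mathcal F$ be admissible on $Z_P$, with $\dim P=\nu$.

1. In degrees $\le\nu$, we have $\operatorname{ch}\mathbb D\mathcal F=\Psi(\operatorname{ch}\mathcal F)$.
2. If $\mathcal F$ is pure of weight zero, then $\operatorname{ch}\mathcal F$ has coefficients in $\mathcal A^+$.
3. For $\kappa^\bullet\in\nu^\bullet-\Sigma^\bullet$, we have
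$$v^{t(\nu^\bullet)}[(T\mathcal F)_{\kappa^\bullet}]=v^{g(\kappa^0,\kappa^-)}\big((\tilde r\otimes1)\,r\operatorname{ch}\mathcal F\big)_{\kappa^\bullet}.$$

*Proof.* When $P^-=0$, there are no forms of positive weight. Lemma 7 then says that, in degrees $(\kappa^0,\nu^+)$,
$$v^{\langle\nu^0,\nu^+\rangle}\operatorname{ch}T_+\mathcal F=r(\operatorname{ch}\mathcal F).\tag{9}$$
Take $\nu^0=\xi\in\Sigma$ and $\nu^+=\kappa$. Let the subscript $o$ denote the component on the open stratum. Then (9) gives
$$[\mathcal F_\kappa]=v^{\langle\xi,\kappa\rangle}[(T_+\mathcal F)_o].$$
Since $T_+$ and restriction to an open set preserve purity, this proves part 2.

Apply the same equality to $\mathbb D\mathcal F$. Braden's theorem and Lemma 6 give
$$\overline{[(\mathbb D\mathcal F)_\kappa]}=v^{-\langle\xi,\kappa\rangle}[(T_-\mathcal F)_o].$$
By Lemma 7 and (8), the trace function corresponding to the right side is
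$$\sum_f\phi^K(f,\cdot)=\sum_\beta H_\beta\,\phi_{\kappa-\beta}.$$
By Proposition 5, its class is $\sum_\beta\Xi_\beta[\mathcal F_{\kappa-\beta}]$. Applying the bar involution proves part 1.

For part 3, Lemma 6 and extension by zero provide an admissible complex on $Z_K$ with trace function $\phi^K$. By Lemma 7 we may thus assume that $P=K$. At $f=0$, the sum defining $T$ is the sum defining $T_+$ for $(P^0\oplus P^-)\oplus P^+$, followed by the sum defining $T_-$ for $P^0\oplus P^-$.

By (9), the first operation induces $v^{-\langle\nu^0+\nu^-,\nu^+\rangle}r$. By (9), part 1 and $T_-\cong\mathbb DT_+\mathbb D$, the second induces $v^{\langle\nu^0,\nu^-\rangle}\tilde r\otimes1$. These results apply in the presence of the extra factor $\mathsf E_{P^+}$, because $Z\times\mathsf E$ is itself a space $Z$ for $I^\bullet$. This proves part 3. ∎

## 7. Proof of Theorem A(a), (b), (d)

**Proposition 9.** Suppose that $\nu\ge\lambda-w\lambda$, and let $\mathcal F$ be admissible and pure of weight zero. Then $\pi\operatorname{ch}\mathcal F\in\mathcal A^+\mathbf B^\imath(\lambda)$. If $\mathcal F$ is perverse, the coefficients lie in $\mathbb N$.

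*Proof.* The sheaf ${}^pH^j\mathcal F$ is pure of weight $j$, so we may assume that $\mathcal F$ is perverse. Each $\mathcal F_\kappa$ then has weights $\le0$ and perverse degrees $\le0$. Proposition 8(2) and (F2) give $\pi\operatorname{ch}\mathcal F\in\mathbb N[v^{-1}]\mathbf B(\lambda)$. The same holds for $\mathbb D\mathcal F$.

Write $\pi\operatorname{ch}\mathcal F=\sum p_bb^\imath$. By Proposition 8(1) and the assumption on $\nu$, we have $\pi\operatorname{ch}\mathbb D\mathcal F=\sum\bar p_bb^\imath$. So both $p_b$ and $\bar p_b$ lie in $\mathbb Z[v^{-1}]$, and $p_b$ is an integer. Reducing modulo $v^{-1}\mathcal L$ shows that $p_b\ge0$. ∎

*Proof of (a).* Given $b\in\mathbf B(\lambda)$, use (F2) and Lemma 3 to choose $w$ and $b_0\in\mathbf B$ with $\pi(b_0)=b$. Let $\kappa$ be the degree of $b_0$. Take any $\nu\in\kappa+\Sigma$ with $\nu\ge\lambda-w\lambda$. Let $\mathcal I$ be the intermediate extension of the sheaf on $Z^\kappa$ that corresponds to $L_{b_0}$ under Lemma 6.

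The sheaf $\mathcal I$ is pure of weight zero, and its restrictions to the other strata lie in negative perverse degrees. Together with Proposition 8(2), this gives
$$\pi\operatorname{ch}\mathcal I\in b+v^{-1}\mathbb N[v^{-1}]\,\mathbf B(\lambda).$$
Proposition 9 now forces
$$\pi\operatorname{ch}\mathcal I=b^\imath.\tag{10}$$
This proves (a). ∎

*Proof of (d).* Combine (a) with the limit $(b^-\eta_\lambda,b'^-\eta_\lambda)\to(b,b')\in\delta_{b,b'}+v^{-1}\mathbb N[[v^{-1}]]$. ∎

**Proposition 10.** For all dominant $\lambda_0,\lambda_-,\lambda_+$, the map $\Phi$ has coefficients in $\mathcal A^+$ with respect to the ıcanonical bases for $I$ and $I^\bullet$.

*Proof.* Fix $b$, and choose $w$ and $\kappa$ as above. Put $\mu_\epsilon=w\lambda_\epsilon$ and $\pi^\bullet=\pi\otimes\pi\otimes\pi$.

The map $\jmath$ sends extremal vectors to tensor products of extremal vectors. Moreover $\Delta(x^+)=\sum x_1^+K_{|x_2|}\otimes x_2^+$ when $r(x)=\sum x_1\otimes x_2$. Hence the component of $\Phi\pi$ of degree $\kappa^\bullet$ is $v^m\pi^\bullet(\tilde r\otimes1)r$, where
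$$\begin{aligned}m&=(\mu_0+\mu_-)\cdot\kappa^+-\mu_0\cdot\kappa^-+g(\mu_0+\kappa^0,\mu_-+\kappa^-)\\&=g(\kappa^0,\kappa^-)+g(\mu_0,\mu_-)+(\mu_0+\mu_-)\cdot(\kappa^+-\tau\kappa^-)+\mu_-\cdot(\kappa^0-\tau\kappa^0).\end{aligned}$$
Thus $m-g(\kappa^0,\kappa^-)$ is constant on each coset of $\mathbb Z\Sigma^\bullet$.

Fix a coset that occurs in $\Phi(b^\imath)$. Choose $\nu^\bullet$ in it with $\nu^\epsilon\ge\lambda_\epsilon-w\lambda_\epsilon$ for each $\epsilon$. Then $\nu=\sum\nu^\epsilon$ lies in $\kappa+\Sigma$, so we can use it in (10). By Proposition 8(3), the part of $\Phi(b^\imath)$ in this coset is a power of $v$ times $\pi^\bullet\operatorname{ch}T\mathcal I$. The complex $T\mathcal I$ is admissible and pure of weight zero. Now apply Proposition 9 to $I^\bullet$. ∎

*Proof of (b).* Choose large $\lambda_0,\lambda_-,\lambda_+$, with $\lambda_0$ in the class $\zeta$ and $\lambda_+-\tau\lambda_-=\mu$. By Lemma 1 and Proposition 10, the vector $\Delta(u)(\eta_{\lambda_0}\otimes\eta_{\lambda_-}\otimes\eta_{\lambda_+})$ has coefficients in $\mathcal A^+$.

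The finitely many basis elements that occur in $\Delta(u)(1_\zeta\otimes1_\mu)$ send this tensor to distinct basis vectors, by §2.2 and [Lu1, 25.2.1]. This proves the first assertion. Taking $\lambda_0=0$ instead proves the second. ∎

## 8. Proof of Theorem A(c)

Let $u=b^\imath_\zeta$, and let $m=(b')^\imath\in\mathbf B^\imath(\lambda)$ have ıweight $\zeta$. It suffices to show that $um$ has coefficients in $\mathcal A^+$. The statement about products then follows by taking $m=u'\eta_\lambda$ with $\lambda\gg0$.

Regard $u$ as a fixed noncommutative polynomial in the $B_i$, whose terms of greatest length represent $b\in\mathbf f$. Add four mutually nonadjacent vertices $\mathsf a,\tau\mathsf a,\mathsf b,\tau\mathsf b$, each joined to every vertex of $I$ by $N$ edges. Tildes refer to the enlarged datum. We have
$$V(\lambda)\subset\tilde V(\lambda+M\omega_{\mathsf a}+M\omega_{\mathsf b}),$$
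compatibly with $\Psi$, canonical bases and forms. Put
$$y=uF_{\mathsf a}F_{\mathsf b}m=uB_{\mathsf a}B_{\mathsf b}m .$$

**Lemma 11.** For $M\gg N\gg0$, the vector $y$ is an ıcanonical basis vector.

*Proof.* Let $\rho=\sum_{i\in I}\omega_i$. The operator $F_{\mathsf a}F_{\mathsf b}$ shifts $\mathbf U$-weights by $2N\rho$, which has ıweight zero. So $y$ is integral and $\Psi$-invariant. We compare its norm with that of
$$z=u(m\otimes\eta_{2N\rho})\in V(\lambda)\otimes V(2N\rho).$$

By adjunction and the triangular decomposition, $(ux,ux)$ is a finite sum of terms $(p_1x,p_2x)$, where $p_1,p_2\in\mathbf U^0\mathbf U^+$ depend only on $u$. The maps $m'\mapsto F_{\mathsf a}F_{\mathsf b}m'$ and $m'\mapsto m'\otimes\eta_{2N\rho}$ commute with the $E_i$ and shift weights equally. The second preserves the form. On each weight space, the first multiplies the form by $(1-v^{-2n})^2/(1-v^{-2})^2$ for some $n\ge M$. Hence, $v^{-1}$-adically,
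$$(y,y)\to(1-v^{-2})^{-2}(z,z)\qquad\text{as }M\to\infty .$$

Next identify the weight spaces of bounded depth in $V(\mu)$, for $\mu\gg0$, with those of $\mathbf f$. As $\mu\to\infty$, we have $K_i^{-1}\to0$, while $E_jK_j^{-1}$ and the form converge. Since $E_{\tau i}K_i^{-1}=E_{\tau i}K_{\tau i}^{-1}k_i$, formula (1) shows that
$$z\to m\otimes\lim_{\mu\in\zeta}u\eta_\mu\qquad\text{as }N\to\infty .$$
Thus $(z,z)\to(m,m)(u,u)\in1+v^{-1}\mathbb Z[[v^{-1}]]$. By (F1), one of $\pm y$ is ıcanonical.

The component of $y$ of greatest depth is $b^-F_{\mathsf a}F_{\mathsf b}b'$. It is nonzero by the same norm comparison, applied to $b^-$ and $b'$. Its coefficients are nonnegative by positivity in $\tilde{\mathbf f}$. So the sign is $+$. ∎

Apply $\Phi$ for the enlarged datum, with $\lambda_0=\lambda$, $\lambda_-=M\omega_{\mathsf b}$ and $\lambda_+=M\omega_{\mathsf a}$. Its target is $\tilde V(\lambda)\otimes Y$, where
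$$Y={}^{\omega\tau}\tilde V(M\omega_{\mathsf b})\otimes\tilde V(M\omega_{\mathsf a}).$$
The standard generator $y_0$ of $Y$ spans a trivial $\mathbf U$-module. After rescaling $\Phi$ by a power of $v$, we therefore have $\Phi(m)=m\otimes y_0$.

Put $y_1=F_{\mathsf a}E_{\tau\mathsf b}y_0$. By (1),
$$\Phi(B_{\mathsf a}B_{\mathsf b}m)=m\otimes y_1+\big(\text{terms with second factor }y_0,\ F_{\mathsf a}y_0\text{ or }E_{\tau\mathsf b}y_0\big).$$
These four vectors of $Y$ are $\Psi$-invariant and generate independent $\mathbf U$-submodules. Each submodule is the tensor product of a lowest and a highest weight module. By (F3) and uniqueness, its canonical basis is part of that of $Y$.

In particular, $\mathbf Uy_1\cong{}^\omega V(N\rho)\otimes V(N\rho)$. Lemma 11 and Proposition 10 show that $\Delta(u)(m\otimes y_1)\in V(\lambda)\otimes\mathbf Uy_1$ has coefficients in $\mathcal A^+$.

Let $\varepsilon$ be the $\mathbf U$-invariant functional on $\mathbf Uy_1$ with $\varepsilon(y_1)=1$ [Lu1, 25.1.4]. It takes the values $0$ and $1$ on the canonical basis, because $\dot{\mathbf B}$ acts on the trivial module by $0$ or $1$ [Lu1, 25.2.1]. Therefore
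$$um=(1\otimes\varepsilon)\,\Delta(u)(m\otimes y_1)\in\mathcal A^+\mathbf B^\imath(\lambda).$$
This completes the proof of Theorem A. ∎

## 9. Proof of Theorem B

We use the following known results, with the numbering of the arXiv version of [We1].

- We have $K_0(\dot{\mathcal U})={}_{\mathcal A}\dot{\mathbf U}$ [We2].
- The category $\mathcal X=\mathcal X^{(-\lambda,\mu)}$ is Krull–Schmidt, and $K_0(\mathcal X)$ is the integral form of ${}^\omega V(\lambda)\otimes V(\mu)$. Adding the red strand induces $m\mapsto m\otimes\eta_\mu$. Duality induces Lusztig's involution $\Psi$, and graded dimensions of morphism spaces are given by $(\Psi x,y)$ [We1, 5.17, 6.7, 7.3].
- Acting on the generating object gives a full functor $\dot{\mathcal U}1_{\mu-\lambda}\to\mathcal X$ [We1, 5.6].
- For our field and parameters, the self-dual indecomposable projective modules over a KLR algebra give the canonical basis of $\mathbf f$ [VV, Ro].

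Add a vertex $\infty$, with $i\cdot\mu$ arrows from $\infty$ to each $i$. Let $\mathbf f_1=\mathbf f\theta_\infty\mathbf f\subset\tilde{\mathbf f}$, with canonical basis $\mathbf B_1$. For any Weyl group element $w$, define
$$\varphi_w:\mathbf f_1\to{}^\omega V(\lambda)\otimes V(\mu),\qquad x\theta_\infty y\mapsto x^-(y^-\eta_{-w\lambda}\otimes\eta_\mu).$$
The next lemma is a form of the thickening realization of [FH1]. We include a proof, which also shows that $\varphi_w$ is well defined.

**Lemma 12.** Every canonical basis vector of ${}^\omega V(\lambda)\otimes V(\mu)$ lies in $\varphi_w(\mathbf B_1)$ for some $w$.

*Proof.* Let $F_i$ act on $\mathbf f\otimes V(\mu)$ by $\theta_i\otimes K_i^{-1}+1\otimes F_i$. Define $\varphi:\mathbf f_1\to\mathbf f\otimes V(\mu)$ as follows. Take the component of $r$ in $\mathbf f_1\otimes\mathbf f$, apply the first factor to $\eta_{\omega_\infty}$, use (F3), and exchange the factors.

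Multiplicativity of $r$ gives $\varphi(\theta_\infty y)=y\otimes\eta_\mu$ and $\varphi(\theta_iz)=F_i\varphi(z)$. Thus $\varphi$ is surjective. By construction, it has coefficients in $\mathcal A^+$ with respect to $\mathbf B_1$ and $\mathbf B\otimes\mathbf B(\mu)$.

Let $e_i$ be the adjoint of left multiplication by $\theta_i$. Then
$$e_i\theta_j-v^{a_{ij}}\theta_je_i=\frac{\delta_{ij}}{1-v^{-2}},\qquad e_i(\theta_\infty y)=v^{-i\cdot\mu}\theta_\infty e_i(y).$$
The adjoint of $F_i$ on $\mathbf f\otimes V(\mu)$ is $e_i\otimes K_i^{-1}+1\otimes vK_i^{-1}E_i$. It satisfies the same two identities, with $F_j$ in place of $\theta_j$ and $y\otimes\eta_\mu$ in place of $\theta_\infty y$. By induction,
$$(\varphi z,\varphi z')=(1-v^{-2})(z,z').$$
So $\varphi$ is bijective. By (F1) and positivity, it induces a bijection from $\mathbf B_1$ to $\mathbf B\otimes\mathbf B(\mu)$ modulo $v^{-1}\mathcal L$.

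Given $b_1\otimes b_2$, use (F2) to write $b_1=b^-\eta_{-w\lambda}$. Choose $z\in\mathbf B_1$ with $\varphi(z)\equiv b\otimes b_2$. Then $\varphi_w(z)\equiv b_1\otimes b_2$ modulo $v^{-1}\mathcal L$. Moreover $\varphi_w(z)$ is $\Psi$-invariant, because $\Psi$ commutes with the $F_i$ and $\Psi(m\otimes\eta_\mu)=\bar m\otimes\eta_\mu$. Hence $\varphi_w(z)=b_1\diamond b_2$. ∎

The key observation is that $\varphi_w$ lifts to a functor, and that this functor need not be full.

Consider KLR diagrams with one strand labelled $\infty$. Set the dot on that strand to zero, and colour the strand red. Since $Q_{i\infty}(y,0)=y^{\,i\cdot\mu}$, the KLR relations become Webster's relations between downward black strands and a red strand labelled $\mu$.

The vector $\eta_{-w\lambda}$ is obtained from $\eta_{-\lambda}$ by applying divided powers, so it is the class of an object of $\mathcal X^{(-\lambda)}$. Applying the diagrams to this object gives a graded additive functor from projective KLR modules to $\mathcal X$. This functor induces $\varphi_w$.

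By [VV, Ro] and Lemma 12, every canonical basis vector of $K_0(\mathcal X)$ is therefore the class of an object. Almost orthonormality shows that the degree zero endomorphism algebra of this object is one-dimensional, so the object is indecomposable. It is self-dual because its class is $\Psi$-invariant. These classes form a basis of $K_0(\mathcal X)$, so they account for all indecomposables up to shift. This proves the theorem for $\mathcal X$.

Finally, let $P$ be a self-dual indecomposable 1-morphism in $\dot{\mathcal U}1_\zeta$. Take $\lambda,\mu\gg0$ with $\mu-\lambda=\zeta$. By fullness, the image of $P$ in $\mathcal X$ is zero or a self-dual indecomposable. By [Lu1, 25.2.1], the finitely many elements of $\dot{\mathbf B}$ that occur in $[P]$ map to distinct canonical basis vectors. Hence $[P]\in\dot{\mathbf B}$. The classes $[P]$ form a basis of ${}_{\mathcal A}\dot{\mathbf U}$, so they exhaust $\dot{\mathbf B}$. ∎
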